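\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{method}{Method}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathsf Z}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}

\title[Order-optimal reconstruction in 3D EIT]{Order-optimal regularized reconstruction for the three-dimensional Calder\'on problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the best possible convergence rate for the three-dimensional Calder\'on problem with noisy data, and give a reconstruction method that attains it. Suppose that the conductivity lies in a bounded subset of $C^s$, $s>1$, and equals one near the boundary, and that the Dirichlet-to-Neumann map is known up to an error $\varepsilon$. Then the method recovers the conductivity with uniform error $O(|\log\varepsilon|^{-s})$. No method does better, even in $L^1$. The method uses an averaged non-physical scattering transform, in which each Fourier mode is probed at a complex frequency of comparable size, followed by $O(\log|\log\varepsilon|)$ correction steps. It follows that $s$ is the sharp exponent in the logarithmic stability estimate on $C^s$, also without the assumption near the boundary.
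\end{abstract}

\maketitle

\section{Introduction}

Electrical impedance tomography seeks the conductivity of a body from voltages and currents on its surface. Its mathematical model is due to Calder\'on \cite{Cal}. Let $\Omega\subset\R^3$ be a bounded domain and $\gamma$ a bounded conductivity with a positive lower bound. A voltage $f\in H^{1/2}(\partial\Omega)$ determines the solution $u_f\in H^1(\Omega)$ of
\[
\nabla\cdot(\gamma\nabla u_f)=0\ \text{ in }\Omega,\qquad u_f=f\ \text{ on }\partial\Omega .
\]
The data are encoded in the Dirichlet-to-Neumann map $\Lambda_\gamma f=\gamma\partial_\nu u_f|_{\partial\Omega}$, and the problem is to recover $\gamma$ from $\Lambda_\gamma$.

For exact data, complex geometrical optics (CGO) solutions give uniqueness \cite{SU} and reconstruction through a non-physical scattering transform \cite{Nac,Nov88}. Both now hold for Lipschitz conductivities \cite{HT,CR,CGR}. Recent preprints prove uniqueness in $W^{1,n}$ for $n\ge4$ \cite{CJLT} and, in three dimensions, in $C^{0,\theta}$ for $\theta>0.815$ \cite{Hol}. Another gives a counterexample in $L^\infty$ \cite{OAI}.

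For noisy data the basic result is Alessandrini's estimate \cite{Ale88},
\begin{equation}\label{eq:stab}
\|\gamma_1-\gamma_2\|_{L^\infty(\Omega)}\le C\,\bigl|\log\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|\bigr|^{-\tau},
\end{equation}
which holds with some $\tau\in(0,1)$ under a smoothness bound. It was extended to $C^{1,\epsilon}$ in \cite{CGRe}; see also \cite{Tar}. Novikov \cite{Nov11} showed that the exponent grows with the smoothness: for Schr\"odinger potentials in $W^{m,1}$ one may take $m-3$; see also \cite{IN}. In the opposite direction, Mandache \cite{Man} showed that for $C^m$ potentials the exponent is at most $5m/3$ in the real case and at most $m$ in the complex case; see also \cite{KRS}. These results leave the sharp exponent in \eqref{eq:stab} undetermined.

A stability estimate does not say how to process a measurement that is not a Dirichlet-to-Neumann map. A regularization strategy based on the scattering transform was given in two dimensions in \cite{KLMS}. Knudsen and Rasmussen \cite{KR} gave one in three dimensions for $C^2$ conductivities. Their main theorem asserts convergence as the noise level tends to zero, without a rate. Here we lower the regularity and obtain the optimal rate, under the following assumptions.

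\begin{assumption}\label{as1}
$\Omega$ is a Lipschitz domain contained in the unit ball of $\R^3$.
\end{assumption}

\begin{assumption}[Parameter and data space]\label{as2}
The numbers $s>1$, $\Pi>1$ and $\rho>0$ are known, and $\Omega_\rho=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge\rho\}$ has interior points. The set $D_s$ consists of all $\gamma$ with
\[
\|\gamma\|_{C^s(\R^3)}\le\Pi,\qquad \gamma\ge\Pi^{-1},\qquad \gamma=1\ \text{ outside }\Omega_\rho .
\]
Here $C^s=C^{n,s-n}$, where $n$ is the largest integer below $s$. The data space is $Y=\mathcal L(H^{1/2}(\partial\Omega),H^{-1/2}(\partial\Omega))$.
\end{assumption}

As in \cite{KLMS,KR}, a \emph{regularization strategy} is a family of continuous maps $\mathcal R_\alpha:Y\to L^\infty(\Omega)$, $\alpha>0$, with $\mathcal R_\alpha\Lambda_\gamma\to\gamma$ as $\alpha\to0$. It is \emph{admissible} with a choice $\alpha(\varepsilon)\to0$ if $\mathcal R_{\alpha(\varepsilon)}\Lambda^\varepsilon\to\gamma$ as $\varepsilon\to0$, uniformly over $\|\Lambda^\varepsilon-\Lambda_\gamma\|_Y\le\varepsilon$.

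\begin{theorem}\label{thm:main}
There are $C_0,C,\varepsilon_0>0$, depending only on $\Omega,s,\Pi,\rho$, such that Method~\ref{method} below is an admissible regularization strategy on $D_s$ with $\alpha(\varepsilon)=C_0/|\log\varepsilon|$ for $\varepsilon<\varepsilon_0$. Moreover,
\[
\|\mathcal R_{\alpha(\varepsilon)}\Lambda^\varepsilon-\gamma\|_{L^\infty(\Omega)}\le C|\log\varepsilon|^{-s}
\]
whenever $\gamma\in D_s$, $0<\varepsilon<\varepsilon_0$ and $\|\Lambda^\varepsilon-\Lambda_\gamma\|_Y\le\varepsilon$.
\end{theorem}

\begin{theorem}\label{thm:lower}
There is $c>0$ such that for every small $\varepsilon$ there are $\gamma_1,\gamma_2\in D_s$ with
\[
\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_Y\le\varepsilon,\qquad \|\gamma_1-\gamma_2\|_{L^1(\Omega)}\ge c|\log\varepsilon|^{-s}.
\]
Hence no map on $Y$ has a worst-case error of smaller order than $|\log\varepsilon|^{-s}$, in any $L^p(\Omega)$ with $1\le p\le\infty$.
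\end{theorem}

\begin{corollary}\label{cor}
Let $\Omega\subset\R^3$ be a bounded smooth domain and $s>1$. For conductivities with $\gamma_j\ge\Pi^{-1}$ and $\|\gamma_j\|_{C^s(\overline\Omega)}\le\Pi$, and small $\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_Y$, estimate \eqref{eq:stab} holds with $\tau=s$. It fails for every $\tau>s$.
\end{corollary}

On the class considered in \cite{KR}, the optimal rate is therefore $|\log\varepsilon|^{-2}$. The Lipschitz endpoint $s=1$ is not covered. Unlike the method of \cite{KR}, ours is not a single pass through the data. It adds $O(\log|\log\varepsilon|)$ correction steps, each consisting of a forward computation and a projection onto a convex set. It needs no initial guess and no non-convex minimization.

Noise restricts the complex frequency to $|\zeta|\lesssim|\log\varepsilon|$. The optimal rate thus requires recovering the Fourier mode $k$ with $|\zeta|$ comparable to $|k|$, whereas the arguments of \cite{KR,LST} need $|\zeta|\gtrsim|k|^{3/2}$. We remove this loss by estimating all modes of one dyadic shell together, first in mean square and then uniformly.

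Several ingredients come from earlier work. Averaging over $\zeta$ is due to Haberman and Tataru \cite{HT}, and our average is that of \cite{CGR}. Chen, Jiang, Liu and Tao \cite{CJLT} prove uniqueness by treating the data as an operator on the characteristic sphere and averaging its Hilbert--Schmidt and trace norms. Lemma~\ref{lem:avg} is an estimate of that kind. The mollified Liouville substitution goes back at least to \cite{PPU}. Iterative correction of scattering data appears in \cite{Nov15,AS}, and Carleman weights are used to produce contractions in \cite{BBE}. The boundary integral equation and its pseudoinverse follow \cite{Nac,KLMS,KR}.

We write $B_r$ for the ball of radius $r$ about $0$. Fix a radial $\varphi\in C_c^\infty(B_2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $B_{3/2}$. Put $\varphi_r=\varphi(\cdot/r)$ and $P_L=\varphi(2D/L)$. The letters $T,L,M,\mu,\nu$ denote powers of two, and $\partial^n$ is any derivative of order $n$. Pairings and dot products are bilinear. The notation $A\lesssim B$ allows a constant depending on the a priori data, and $A\lessapprox B$ means $A\le C_\epsilon T^\epsilon B$ for every $\epsilon>0$.

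Section~\ref{sec:2} constructs the averaged scattering transform. Section~\ref{sec:3} estimates the effect of noise and of truncation. Section~\ref{sec:4} defines the strategy and proves Theorem~\ref{thm:main}. Section~\ref{sec:5} proves Theorem~\ref{thm:lower} and Corollary~\ref{cor}.

\section{The non-linear scattering transform}\label{sec:2}

Fix $\sigma\in(1,2)$ with $\sigma\le s$, and put
\[
\delta=(\sigma-1)/4,\qquad \beta=1+2\delta,\qquad\text{so that }\ \sigma-\beta=\beta-1=2\delta .
\]
We write $\gamma=e^{2a}$. Let $\K$ be a closed ball about $0$ in the space of real $C^s$ functions vanishing outside $\Omega_\rho$, large enough to contain $\frac12\log\gamma$ for all $\gamma\in D_s$. It is convex, and compact in the uniform norm. All estimates below are uniform in $a\in\K$.

Let $v\in\R^3$ with $T\le t=|v|\le2T$. Put $Z=\nabla+v$, $\Z_0=1$ and $\Z_j=Z_j/T$ for $j=1,2,3$. The operator $e^{-v\cdot x}\Delta e^{v\cdot x}=Z\cdot Z$ has symbol
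\[
p(\eta)=t^2-|\eta|^2+2iv\cdot\eta ,
\]
which vanishes on the circle $\Sigma=\{\eta\perp v:|\eta|=t\}$. Let $d(\eta)=\operatorname{dist}(\eta,\Sigma)$. If $\eta$ has component $\eta_3$ along $v$ and $\eta'$ orthogonal to $v$, then $p=(t-|\eta'|+i\eta_3)(t+|\eta'|+i\eta_3)$. Thus $|p|\approx d\,(T+d)$.

Let $G$ be convolution with Faddeev's fundamental solution $g=\mathcal F^{-1}(1/p)$, and let $\mathcal G=e^{v\cdot x}Ge^{-v\cdot x}$. Subscripts $\pm$ refer to the vectors $\pm v$. The transposes of $G_+$ and $Z_+$ are $G_-$ and $-Z_-$.

Write $\varphi_4=\sum_{1\le\mu\le T}\chi_\mu$, where $\chi_\mu=\varphi_{4/\mu}-\varphi_{2/\mu}$ for $\mu<T$ and $\chi_T=\varphi_{4/T}$. Let $G_\mu$ be convolution with $\chi_\mu g$, and define
\[
m=\frac1{(1+d)(T+d)},\qquad m_1=\frac1{T(1+d)},\qquad \pi_\mu=\frac{\mu}{\mu+\min(d,T)} .
\]

\begin{lemma}\label{lem:kernel}
We have $|\widehat{\varphi_4g}|\lesssim m$, $|\widehat{\chi_\mu g}|\lesssim\pi_\mu m$ and $|\partial^ng(y)|\lesssim(T+|y|^{-1})^{1+n}$.
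\end{lemma}

\begin{proof}
The mean of $1/|p|$ over a ball of radius $\mu\le T$ about $\eta$ is at most $C(\mu+d(\eta))^{-1}(T+d(\eta))^{-1}$. Since $|\widehat{\chi_\mu}(\eta)|\lesssim\mu^{-3}(1+|\eta|/\mu)^{-N}$ for every $N$, the same bound holds for $\widehat{\chi_\mu}*(1/p)$. With $\mu=1$ it holds for $\widehat{\varphi_4}*(1/p)$. This proves the first claim, and the second when $\mu=T$ or $d\le4\mu$.

Otherwise $\int\widehat{\chi_\mu}=0$, and we may subtract $1/p(\eta)$ inside the convolution. As $|\nabla(1/p)|\lesssim d^{-2}(T+d)^{-1}$, this gains a factor $\mu/d\lesssim\pi_\mu$.

For the last claim, split $1/p$ smoothly at $|\eta|\approx12T$. The inner part has $L^1$ norm $O(T)$, and the outer part is a symbol of order $-2$.
\end{proof}

If $H$ is supported in $B_4$, then $GH=\sum_\mu G_\mu H$ on $B_2$. In this situation $G$ acts as a Fourier multiplier bounded by $Cm$, and $\Z_jG$ as one bounded by $Cm_1$. In particular $\|GH\|_T\lesssim\|H\|_{L^2}$, where
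\[
\|V\|_T^2=T^2\|V\|_{L^2(B_2)}^2+\|\nabla V\|_{L^2(B_2)}^2 .
\]

Let $b$ be the mollification of $a$ by a fixed even kernel rescaled to $B_{1/(2T)}$, and let $h=a-b$. Then
\[
\|b\|_{C^\sigma}\lesssim1,\qquad |h|\lesssim T^{-\sigma},\qquad |\nabla h|\lesssim T^{1-\sigma},\qquad|\nabla^2b|\lesssim T^{2-\sigma}.
\]
The conductivity equation for $u=e^{v\cdot x}U$ reads $(p(D)+2\nabla a\cdot Z)U=0$. A direct computation gives
\begin{gather*}
e^{b}(p(D)+2\nabla a\cdot Z)e^{-b}=p(D)-Q,\qquad Q=\sum_{j=0}^3q_j\Z_j,\\
q_0=\Delta b+|\nabla b|^2+2\nabla h\cdot\nabla b,\qquad q_j=-2T\partial_jh\quad(j=1,2,3).
\end{gather*}
The $q_j$ are supported in $B_{3/2}$ and do not depend on $v$. Each has the form $c'+\nabla\cdot c''$ with $|c'|+|c''|\lesssim1$. Moreover,
\begin{equation}\label{eq:Q}
|q_j|\lesssim T^{2-\sigma},\qquad \|QV\|_{L^2}\lesssim T^{1-\sigma}\|V\|_T .
\end{equation}
From now on $T\ge T_0$, where $T_0$ is so large that $GQ$ has norm at most $1/2$ for $\|\cdot\|_T$. We enlarge $T_0$ once more in Section~\ref{sec:4}. The constants in Section~\ref{sec:3} do not depend on that choice.

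Call a function \emph{outgoing} if it equals $GH$ with $H\in L^2$ supported in $\overline B_2$. An $H^2$ function $R$ supported in $\overline B_2$ is outgoing, since $R=Gp(D)R$. Hence multiplication by $e^{\pm b}$ preserves outgoing functions. By a Neumann series, for each $H\in L^2(B_2)$ there is exactly one outgoing $R$ with
\begin{equation}\label{eq:solve}
(p(D)+2\nabla a\cdot Z)R=H,\qquad\text{and}\qquad\|R\|_T\lesssim\|H\|_{L^2}.
\end{equation}

For $\xi,\xi'\in\Sigma$ put
\[
e_+=e^{i\xi\cdot x},\quad e_-=e^{-i\xi'\cdot x},\quad \zeta_+=v+i\xi,\quad\zeta_-=-v-i\xi',\quad k=\xi'-\xi .
\]
Then $\zeta_\pm\cdot\zeta_\pm=0$ and $e_+e_-=e^{-ik\cdot x}$. The CGO solutions are
\[
u_\pm=e^{\pm v\cdot x-b}V_\pm,\qquad V_\pm=e_\pm+\psi_\pm,\qquad\psi_\pm=G_\pm Q_\pm V_\pm .
\]
We omit the sign when it plays no role. With $\mathcal D=\nabla\cdot(\gamma-1)\nabla$ we have $\mathcal Du=-\Delta u$, so the CGO solutions satisfy
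\begin{equation}\label{eq:LS}
u_\pm=e^{\zeta_\pm\cdot x}-\mathcal G_\pm\mathcal Du_\pm .
\end{equation}
Define the scattering transform and its linearization by
\begin{align*}
\mathbf t_a&=\langle(\Lambda_\gamma-\Lambda_1)u_+,e^{\zeta_-\cdot x}\rangle=-\langle\mathcal Du_+,e^{\zeta_-\cdot x}\rangle,\\
X_a[F]&=2\int F\gamma\,\nabla u_+\cdot\nabla u_-\,dx .
\end{align*}

\begin{lemma}\label{lem:diff}
For $a_1,a_2\in\K$ and $w=a_1-a_2$,
\[
\mathbf t_{a_1}-\mathbf t_{a_2}=\int(\gamma_1-\gamma_2)\nabla u_{1,+}\cdot\nabla u_{2,-}\,dx=\int_0^1X_{a_2+\tau w}[w]\,d\tau .
\]
\end{lemma}

\begin{proof}
The first integral equals $\langle u_{1,+},\mathcal D_2u_{2,-}\rangle-\langle\mathcal D_1u_{1,+},u_{2,-}\rangle$. Insert \eqref{eq:LS} for the factors to which no $\mathcal D_j$ is applied. The terms containing $\mathcal G_\pm$ cancel, leaving $\mathbf t_{a_1}+\langle e^{\zeta_+\cdot x},\mathcal D_2u_{2,-}\rangle$. The case $a_1=a_2$ identifies the last term as $-\mathbf t_{a_2}$.

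The Neumann series shows that $u_\pm$ is continuous in $H^1(B_2)$ along the segment from $a_2$ to $a_1$. The first identity can therefore be differentiated along it.
\end{proof}

For $0<|k|\le T$, $t\in[T,2T]$ and a unit vector $\omega\perp k$, take
\[
\zeta_\pm=-\tfrac i2k\pm\Bigl(t\omega+i\bigl(t^2-\tfrac14|k|^2\bigr)^{1/2}\,\omega\times\tfrac k{|k|}\Bigr).
\]
For a function $X$ of $(\zeta_+,\zeta_-)$, let $\overline X(k)$ be its mean over $t$ and $\omega$. The bar never denotes conjugation. Let $\vartheta_{T_0}$ be the symbol of $P_{T_0}$, and for $T>T_0$ let $\vartheta_T$ be the symbol of $P_T-P_{T/2}$. Define
\[
\Phi_T(a)=\mathcal F^{-1}\bigl(\vartheta_T\overline{\mathbf t_a}\bigr),\qquad
\Phi^L(a)=\sum_{T_0\le T\le L}\Phi_T(a),\qquad
\mathcal X_T[F]=\mathcal F^{-1}\bigl(\vartheta_T\overline{X_a[F]}\bigr).
\]
One may think of $\Phi^L(a)$ as an approximation of $P_L(\gamma^{-1/2}\Delta\gamma^{1/2})$.

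\section{Regularized reconstruction by truncation}\label{sec:3}

\subsection{The perturbed boundary integral equation}
Let $\tr$ be the trace on $\partial\Omega$, and let $\mathcal S=-\tr\mathcal G\tr^*$ be Faddeev's single layer operator, where $\tr^*$ is the transpose of $\tr$. The kernel of $\mathcal G$ is $-1/(4\pi|y|)$ plus a harmonic function depending continuously on $v$, so $\mathcal S$ is norm continuous in $v$. For $\Lambda\in Y$ put $B(\Lambda)=I+\mathcal S(\Lambda-\Lambda_1)$.

\begin{lemma}\label{lem:bie}
There is $C_1$ with the following property. If $\|\Lambda^\varepsilon-\Lambda_\gamma\|_Y\le\varepsilon\le e^{-C_1t}$, then $B(\Lambda^\varepsilon)$ is invertible on $H^{1/2}(\partial\Omega)$, its inverse has norm at most $e^{C_1t}$, and
\[
\bigl|\langle(\Lambda^\varepsilon-\Lambda_1)B(\Lambda^\varepsilon)^{-1}e^{\zeta_+\cdot x},e^{\zeta_-\cdot x}\rangle-\mathbf t_a\bigr|\le e^{C_1t}\varepsilon .
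\]
\end{lemma}

\begin{proof}
Since $\langle\eta\rangle^2m\lesssim T$, we have $\|\mathcal S\|\le e^{Ct}$. Let $u_f^0$ be the harmonic extension of $f$, and let $z=u_f-u_f^0\in H^1_0(\Omega)$, extended by zero. The weak definition of $\Lambda_\gamma$ gives $-\tr^*(\Lambda_\gamma-\Lambda_1)f=\mathcal Du_f+\Delta z$. Now $\mathcal G\Delta z=z$ has zero trace, and $\mathcal Du_f=2\nabla a\cdot\nabla u_f$. Hence
\[
B(\Lambda_\gamma)f=\tr\bigl(u_f+2\mathcal G(\nabla a\cdot\nabla u_f)\bigr),
\]
and the function in brackets is harmonic in $\Omega$.

It follows that $B(\Lambda_\gamma)f=f'$ exactly when $u_f=u_{f'}^0+e^{v\cdot x}R$ in $\Omega$, where $R$ solves \eqref{eq:solve} with $H=-2e^{-v\cdot x}\nabla a\cdot\nabla u^0_{f'}$. So $B(\Lambda_\gamma)$ is invertible, with inverse bounded by $e^{Ct}$. By \eqref{eq:LS}, $B(\Lambda_\gamma)\tr u_+=\tr e^{\zeta_+\cdot x}$.

Finally $\|B(\Lambda^\varepsilon)-B(\Lambda_\gamma)\|\le e^{Ct}\varepsilon$, and a Neumann series gives all three claims.
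\end{proof}

\subsection{Averages over the complex frequency}
Let $\E$ be the expectation when $t$ is uniform in $[T,2T]$, $v/t$ is uniform on the sphere, and $\xi,\xi'$ are independent and uniform on $\Sigma$. Given $t$, the vector $k$ is rotation invariant and $|k|$ is a random chord length. So $k$ has density
\[
(2\pi^2|k|^2)^{-1}(4t^2-|k|^2)^{-1/2},\qquad|k|<2t .
\]
After averaging in $t$, the density is $\lesssim T^{-1}|k|^{-2}$ everywhere. Given $t$ and $k$, the vector $v/t$ is uniform on the circle orthogonal to $k$. There remain two equally likely choices of $(\xi,\xi')$, one of which is used in $\overline X$. Therefore
\begin{equation}\label{eq:dom}
\int_{|k|\le T}|\overline X(k)|^n\,\frac{dk}{|k|^2}\lesssim T\,\E|X|^n,\qquad n=1,2 .
\end{equation}

For fixed $v$, let $\lambda_\Sigma$ be the uniform probability measure on $\Sigma$. For a family $S=(S_\xi)_{\xi\in\Sigma}$ in a Hilbert space, let $\|S\|_\op$ be the norm of the map $y\mapsto\int S_\xi\,y(\xi)\,d\lambda_\Sigma$ on $L^2(\lambda_\Sigma)$.

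Suppose that $X=\langle S'_{\xi'},\mathcal MS_\xi\rangle$, where the operator $\mathcal M$ depends only on $v$. Then $X$ is the kernel of a product of three operators, and so
\begin{equation}\label{eq:HS}
\iint|X|^2d\lambda_\Sigma\,d\lambda_\Sigma\le\|S'\|_\op^2\min\Bigl\{\|\mathcal M\|_\HS^2\|S\|_\op^2,\ \|\mathcal M\|^2\!\int\|S_\xi\|^2d\lambda_\Sigma\Bigr\}.
\end{equation}
The second bound and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:first}
\E|X|\le\sup_v\|S'\|_\op\,\bigl(\E\|\mathcal M\|_\HS^2\bigr)^{1/2}\bigl(\E\|S\|^2\bigr)^{1/2}.
\end{equation}
Put $\|c\|_*=\|c\|_{H^{-1}}+T^{-1}\|c\|_{L^2}$.

\begin{lemma}\label{lem:avg}
Let $c$ be a function that does not depend on $v,\xi,\xi'$.
\begin{enumerate}
\item[(i)] If $\mathsf m,\mathsf m'$ are multipliers depending on $v$ and bounded by $m$, then
\[
\E\|\mathsf m'(D)\,c\,\mathsf m(D)\|_\HS^2\lessapprox T^{-3}\|c\|_{H^{-1}}^2 .
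\]
If they are bounded by $m_1$, the same holds with $\|c\|_*$.
\item[(ii)] $\E\|\pi_\mu(D)(ce)\|_{L^2}^2\lessapprox\mu^2\|c\|_*^2$, and $\E\|\psi\|_T^2\lessapprox1$.
\item[(iii)] If $c$ is supported in $B_4$, then $\|ce\|_\op\lesssim T^{-1/2}\|c\|_{L^\infty}$ in $L^2$. With respect to $\|\cdot\|_T$ we have $\|e\|_\op+\|V\|_\op\lesssim T^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf 1_\mu$ be the indicator of $B_{2\mu}$ divided by its volume. If $d(\eta)\le\mu$, then $\lambda_\Sigma(B(\eta,2\mu))\gtrsim\mu/(T+\mu)$. Splitting dyadically in $d$, we get
\[
m^2\lesssim\sum_{\mu\ge1}(T+\mu)^{-1}\,\mathbf 1_\mu*\lambda_\Sigma ,\qquad\text{where}\quad\sum_{\mu\ge1}(T+\mu)^{-1}\lessapprox T^{-1}.
\]
The measure $\E(\lambda_\Sigma*\lambda_\Sigma)$ is the law of $k$. Also $\mathbf 1_\mu*|k|^{-2}\lesssim\langle k\rangle^{-2}$ and $\mathbf 1_\mu*\langle k\rangle^{-2}\lesssim\langle k\rangle^{-2}$. Hence
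\[
\E(m^2*\lambda_\Sigma)\lessapprox T^{-2}\langle k\rangle^{-2},\qquad\E(m^2*m^2)\lessapprox T^{-3}\langle k\rangle^{-2}.
\]
Since $m_1^2\lesssim m^2+T^{-2}(T+|\eta|)^{-2}$ and $\int m^2\lessapprox T^{-1}$, it follows that
\[
\E(m_1^2*\lambda_\Sigma)\lessapprox T^{-2}\langle k\rangle^{-2},\qquad\E(m_1^2*m_1^2)\lessapprox T^{-3}(\langle k\rangle^{-2}+T^{-2}).
\]

The squared Hilbert--Schmidt norm in (i) is at most $C\int|\hat c|^2(m^2*m^2)\,dk$, or the same expression with $m_1$. This proves (i).

The first part of (ii) follows from $\pi_\mu\le\mu Tm_1+\mu/T$. In the same way, $\E\|G(ce)\|_T^2\lessapprox\|c\|_{H^{-1}}^2$ for $c$ supported in $B_4$. Now $\|\psi\|_T\le2\|GQe\|_T$, and $Qe$ is a combination of the $q_je$ with bounded coefficients. Since $\|q_j\|_{H^{-1}}\lesssim1$, the second part follows.

The Gram kernel of the family $\varphi_4e$ is $\widehat{\varphi_4^2}(\xi'-\xi)$, whose absolute integral against $\lambda_\Sigma$ is $O(1/T)$. Schur's test gives the bounds for $ce$ and $e$. The bound for $V$ follows because $(I-GQ)^{-1}$ does not depend on $\xi$.
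\end{proof}

A plane wave can itself be written with a source. On $B_2$ we have $e=GS^0$, where $S^0=p(D)(\varphi_2e)=(2\zeta\cdot\nabla\varphi_2+\Delta\varphi_2)e$. Lemma~\ref{lem:avg} and \eqref{eq:Q} give, in $L^2$,
\begin{equation}\label{eq:src}
\|S^0\|_\op\lesssim T^{1/2},\qquad\|Qe\|_\op+\|QV\|_\op\lesssim T^{3/2-\sigma},\qquad\E\|Q\psi\|_{L^2}^2\lessapprox T^{2-2\sigma}.
\end{equation}

\subsection{Truncation of the scattering transform}
We study $\mathcal X_T[F]$ for two kinds of $F$. The first kind is smooth and represents the frequencies that are retained.

\begin{lemma}\label{lem:low}
For $F\in C_c^\infty(B_2)$ and $T\ge T_0$,
\[
\|\mathcal X_T[F]-\vartheta_T(D)(\Delta F+2\nabla a\cdot\nabla F)\|_{H^{\beta-2}}\lesssim T^{-\delta}\|F\|_{H^1}.
\]
\end{lemma}

\begin{proof}
We have $2\gamma\nabla u_+\cdot\nabla u_-=\nabla\cdot(\gamma\nabla(u_+u_-))$ and $u_+u_-=e^{-2b}V_+V_-$. Two integrations by parts give
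\begin{equation}\label{eq:f}
X_a[F]=\int fV_+V_-\,dx,\qquad f=\nabla\cdot(e^{2h}\nabla F)+2e^{2h}\nabla b\cdot\nabla F .
\end{equation}
Here $\|f\|_{H^{-1}}\lesssim\|F\|_{H^1}$ and
\[
\|f-\Delta F-2\nabla a\cdot\nabla F\|_{H^{-1}}\lesssim T^{1-\sigma}\|F\|_{H^1}.
\]

Next, $X_a[F]-\hat f(k)=\int f(\psi_+V_-+e_+\psi_-)\,dx$. Both terms have the form in \eqref{eq:HS} with $\mathcal M=G_-fG_+$. In each, one source is $QV$ and the other is $S^0$ or $S^0+QV$. By \eqref{eq:src} and Lemma~\ref{lem:avg}(i),
\[
\E|X_a[F]-\hat f(k)|^2\lessapprox T\cdot T^{-3}\cdot T^{3-2\sigma}\|F\|_{H^1}^2 .
\]
By \eqref{eq:dom}, the function in the lemma has $H^{-1}$ norm $\lessapprox T^{1-\sigma}\|F\|_{H^1}$. Its spectrum lies in $\overline B_T$, and $\beta-\sigma=-2\delta$.
\end{proof}

The second kind represents the frequencies that are discarded. Fix $K=128$. We call $F$ \emph{oscillating} if $F=\varphi F_0$, where $|F_0|\le1$ and $\widehat{F_0}$ vanishes in $B_{KT/2}$. By a \emph{weight} we mean a smooth function of $(\zeta_+/T,\zeta_-/T)$ whose derivatives are bounded independently of $T$.

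\begin{lemma}\label{lem:high}
Let $F$ be oscillating. Then $X_a[F]=\mathcal W(V_+,V_-)+O(T^{-N})$ for every $N$, where $\mathcal W$ is a bilinear form depending on $v$ with
\begin{equation}\label{eq:W1}
|\mathcal W(V,V')|\lesssim T^{-\sigma}\|V\|_T\|V'\|_T .
\end{equation}
Moreover, $\mathcal W(V,e_-)$ is a rapidly convergent series of terms
\begin{equation}\label{eq:W2}
\theta\int W e_-\,\Z_{j,+}V\,dx,\qquad |W|\le T^{2-\sigma},
\end{equation}
where $\theta$ is a weight and $W=W(x)$ is supported in $B_2$. The same holds for $\mathcal W(e_+,V')$ with the signs exchanged. Finally,
\[
\|\mathcal X_T[F]\|_{H^{\beta-2}}\lesssim T^{-\delta}\qquad\text{for }T>T_0 .
\]
\end{lemma}

\begin{proof}
With $\mathcal L=e^h(Z-\nabla b)$ we have $\gamma\nabla u_+\cdot\nabla u_-=\mathcal L_+V_+\cdot\mathcal L_-V_-$. Let $G^\sharp$ be the multiplier $(1-\varphi_{8T})/p$, let $A=P_T\nabla a$, and put
\[
\mathcal H=(Z-A)G^\sharp Q+(e^h-1)Z+(A-e^h\nabla b).
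\]
Since $|A-\nabla a|\lesssim T^{1-\sigma}$, we have $\|\mathcal HV\|_{L^2(B_2)}\lesssim T^{-\sigma}\|V\|_T$.

For the CGO solution,
\[
(\mathcal L-\mathcal H)V=(Z-A)\bigl(e+(G-G^\sharp)QV\bigr).
\]
This function is bounded by $T^C$ on $\R^3$ and has spectrum in $\overline B_{17T}$. Let $\Psi$ be the dot product of these functions for the two signs. The spectra of $F_0$ and $(P_T\varphi)\Psi$ are disjoint, so
\[
\int F\Psi\,dx=\int F_0\,(\varphi-P_T\varphi)\Psi\,dx=O(T^{-N}).
\]
The first assertion and \eqref{eq:W1} therefore hold with
\[
\mathcal W(V,V')=2\int F\,(\mathcal H_+V\cdot\mathcal L_-V'+\mathcal L_+V\cdot\mathcal H_-V'-\mathcal H_+V\cdot\mathcal H_-V')\,dx .
\]

To prove \eqref{eq:W2}, conjugate $G^\sharp$ and $ZG^\sharp$ by a plane wave. The results are symbols of order $-2$ and $-1$ supported in $|\eta|\ge9T$. Their kernels have $L^1$ norms $O(T^{-2})$ and $O(T^{-1})$. They are smooth in $\zeta\in\R^6$ for $|\operatorname{Re}\zeta|,|\operatorname{Im}\zeta|\le3T$, and each derivative gains $T^{-1}$.

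Thus $\mathcal L_-e_-=O(T)e_-$ and $\mathcal H_-e_-=O(T^{1-\sigma})e_-$. In the terms containing $\mathcal H_+V$, transpose $(Z_+-A)G_+^\sharp$ onto the other factor, which then becomes $O(1)e_-$. This gives
\[
\mathcal W(V,e_-)=\sum_j\int W_j(x,\zeta_-)\,e_-\,\Z_{j,+}V\,dx,\qquad|\partial_\zeta^nW_j|\lesssim T^{2-\sigma-n}.
\]
Cut $W_j$ off in $\zeta_-/T$ and expand in a Fourier series in that variable to obtain \eqref{eq:W2}. Every estimate below involves only finitely many derivatives of the weight, so the series may be treated term by term.

For the last assertion write
\[
\mathcal W(V_+,V_-)=\mathcal W(e_+,e_-)+\mathcal W(\psi_+,V_-)+\mathcal W(e_+,\psi_-).
\]
The first term is a series of terms $\theta\,\widehat W(k)$. Since $|k|\approx T$ on the support of $\vartheta_T$, it contributes $O(T^{1-\sigma})$ in $H^{-1}$. By \eqref{eq:W1}, the second bound in \eqref{eq:HS} and Lemma~\ref{lem:avg}, the other two terms have mean square $\lessapprox T^{1-2\sigma}$. We conclude from \eqref{eq:dom} as in Lemma~\ref{lem:low}.
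\end{proof}

\subsection{Uniform estimates}
For $T>T_0$ put
\[
\mathcal I[X]=\sup_{x_0}\Bigl|\int\vartheta_T(k)|k|^{-2}e^{ik\cdot x_0}\,\overline X(k)\,dk\Bigr| .
\]
By \eqref{eq:dom}, $\mathcal I[X]\lesssim T\,\E|X|$. This bound suffices for the higher terms of the Born series. For the lowest terms we must also use the oscillation in $k$.

\begin{lemma}\label{lem:tri}
Let $\theta$ be a weight. Then $\mathcal I[X]\lessapprox T^{1-\beta}$ in the following two cases.
\begin{enumerate}
\item[(a)] $X=\theta\int f\phi_+\phi_-\,dx$, where $f$ is given by \eqref{eq:f} with $\|F\|_{H^\beta}\le1$. Each $\phi_\pm$ is either $e_\pm$ or some $G_\pm(q_je_\pm)$, and at least one is of the second type.
\item[(b)] $X=\theta\int q_j\phi_+\phi_-\,dx$, where $\phi_-=\Z_iG_-(We_-)$ with $W$ as in \eqref{eq:W2}, and $\phi_+$ is either $e_+$ or some $\Z_{i'}G_+(q_{j'}e_+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
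\emph{Decomposition.} Let $c$ be a function $q_j$ or $W$ occurring inside $\phi_\pm$. Write $c=\sum_{1\le\nu\le T}\varphi_2c^\nu$, where
\[
c^1=P_1c,\qquad c^\nu=(P_\nu-P_{\nu/2})c\quad(1<\nu<T),\qquad c^T=(1-P_{T/2})c .
\]
The bounds on $b$ and $h$ give $|q_j^\nu|\lesssim\nu^{2-\sigma}$, and clearly $|W^\nu|\lesssim T^{2-\sigma}$. Each $\phi_\pm$ that is not a plane wave is, on $B_2$, a sum of $O(\log^2T)$ pieces $\Z_iG_\mu(\varphi_2c^\nu e)$. In case (a) we have $i=0$. It suffices to treat one piece for each sign. To such a piece we attach the number
\[
\ell=\frac{T\mu}{\mu+\nu},\qquad\text{which satisfies}\qquad\max\Bigl(\frac\mu2,\frac T{2\nu}\Bigr)\le\ell\le T .
\]
To a plane wave we attach $\ell=T$.

\emph{Smoothness in $\zeta$.} We have $G_\mu(\varphi_2c^\nu e)=\mathcal A e$, where
\[
\mathcal A=(\chi_\mu g_\zeta)*(\varphi_2c^\nu),\qquad g_\zeta(y)=e^{-iy\cdot\operatorname{Im}\zeta}g(y).
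\]
We claim that derivatives along the cone $\zeta\cdot\zeta=0$ satisfy
\begin{equation}\label{eq:amp}
\|\partial_\zeta^n\mathcal A\|_{C^1}\le C_nT^C\ell^{-n},
\end{equation}
with $C$ independent of $n$.

The Fourier transform of $g_\zeta$ is $(2i\zeta\cdot\eta-|\eta|^2)^{-1}$. Hence $g_{\lambda O\zeta}(y)=\lambda g_\zeta(\lambda O^{-1}y)$ for $\lambda>0$ and rotations $O$, and these transformations act transitively on the cone minus the origin. So $T^n\partial_\zeta^ng_\zeta$ is a bounded combination of products of at most $n$ vector fields $y_i\partial_j$ applied to $g_\zeta$.

On the support of $\chi_\mu$ we have $|y|\lesssim1/\mu$. If $\nu=T$, Lemma~\ref{lem:kernel} shows that each vector field costs a factor $CT/\mu$. We put the $x$-derivative on the kernel, which stays integrable. If $\nu<T$, we integrate by parts and let all derivatives fall on $\chi_\mu(y)(\varphi_2c^\nu)(x-y)$. Each vector field then costs $C(1+\nu/\mu)$. In both cases the cost is at most $CT/\ell$, which proves \eqref{eq:amp}.

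\emph{Localization.} Let $\phi$ be the piece with the smaller $\ell$, and let $\phi'$ be the other one. We may assume that $\phi$ is not a plane wave. From now on $\ell,\mu,\nu,c$ refer to $\phi$.

After a partition of unity in $k/|k|$, we can parametrize $\omega$ by an angle so that $\partial_k^n\zeta_\pm=O(T^{1-n})$. The product $\phi\phi'$ is $e^{-ik\cdot x}$ times an amplitude controlled by \eqref{eq:amp}. Fix $x_0$, and put $r=T^\epsilon/\ell$. Repeated integration by parts in $k$ shows that
\[
\int\vartheta_T(k)|k|^{-2}e^{ik\cdot x_0}\,\overline{\theta\,\phi(x)\phi'(x)}\,dk=O(T^{-N})\qquad\text{for }|x-x_0|\ge r .
\]
In case (a) the same holds for the gradient in $x$.

Write $\varphi^r=\varphi((\cdot-x_0)/r)$. Up to an error $O(T^{-N})$, we may thus replace the middle function $f$ or $q_j$ by $\varphi^rf$ or $\varphi^rq_j$. The kernel of $G_\mu$ is supported in $B_{8/\mu}$, and $r\le2T^\epsilon/\mu$. So we may also replace the source of $\phi$ by $\tilde ce$, where $\tilde c=\varphi^{r'}\varphi_2c^\nu$ and $r'=12T^\epsilon/\mu$.

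\emph{Size of the localized functions.} For $2\le q\le\infty$ and $r>0$,
\[
\|\varphi^r(c'+\nabla\cdot c'')\|_{H^{-1}}\lesssim r^{3/2-3/q}(\|c'\|_{L^q}+\|c''\|_{L^q}).
\]
This follows from H\"older's inequality, using $L^{6/5}\subset H^{-1}$ for the term $\nabla\varphi^r\cdot c''$ when $r\le1$.

For $f$ we take $3/2-3/q=\beta-1$, so that $H^{\beta-1}\subset L^q$. For $q_j$ and $c^\nu$ we take $q=\infty$. When $\nu>1$, the function $c^\nu$ is the divergence of a field bounded by $C\|c^\nu\|_{L^\infty}/\nu$. We obtain
\[
\|\varphi^rf\|_{H^{-1}}\lesssim r^{\beta-1},\qquad\|\varphi^rq_j\|_*\lesssim r^{3/2},\qquad\|\tilde c\|_*\lesssim(r')^{3/2}\|c^\nu\|_{L^\infty}/\nu .
\]

\emph{The estimate.} By Lemma~\ref{lem:kernel}, the localized $\phi$ equals $\mathsf m(D)S$ with $S=\pi_\mu(D)(\tilde ce)$. Here $|\mathsf m|\lesssim m$ in case (a) and $|\mathsf m|\lesssim m_1$ in case (b). By Lemma~\ref{lem:avg}(ii),
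\[
(\E\|S\|_{L^2}^2)^{1/2}\lessapprox\mu\|\tilde c\|_*\lesssim T^{3\epsilon/2}\|c^\nu\|_{L^\infty}/\nu .
\]
Similarly $\phi'=\mathsf m'(D)S'$ on $B_2$, with $\|S'\|_\op\lesssim T^{1/2}n'$. Here $n'=1$ if $\phi'$ is a plane wave, and $n'=T^{1-\sigma}$ otherwise.

Apply \eqref{eq:dom}, \eqref{eq:first} and Lemma~\ref{lem:avg}(i). The factors $T$, $T^{1/2}$ and $T^{-3/2}$ cancel. As $\epsilon$ is arbitrary, the contribution of the two pieces is
\[
\lessapprox n'\,\ell^{1-\beta}\,\|c^\nu\|_{L^\infty}/\nu\quad\text{in case (a)},\qquad
\lessapprox n'\,\ell^{-3/2}\,\|c^\nu\|_{L^\infty}/\nu\quad\text{in case (b)}.
\]
In case (a) this is at most $C\ell^{1-\beta}\nu^{1-\sigma}\le C(\ell\nu)^{1-\beta}\lesssim T^{1-\beta}$. In case (b) with $c=W$, it is at most $C\ell^{-3/2}T^{2-\sigma}/\nu\lesssim T^{1-\sigma}$, because $T/\nu\le2\ell$. In case (b) with $c=q_{j'}$, the other piece contains $W$. Then $n'=T^{1-\sigma}$ and the remaining factors are bounded.
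\end{proof}

\begin{lemma}\label{lem:sup}
Let $T>T_0$. If $F\in C_c^\infty(B_2)$, then
\[
\|\Delta^{-1}\mathcal X_T[F]-\vartheta_T(D)F\|_{L^\infty}\lesssim T^{-\delta}\|F\|_{H^\beta}.
\]
If $F$ is oscillating, then $\|\Delta^{-1}\mathcal X_T[F]\|_{L^\infty}\lesssim T^{-\delta}$.
\end{lemma}

\begin{proof}
Write $\psi=\psi^1+\psi^2$ with $\psi^1=GQe$ and $\psi^2=GQ\psi$. The function $\psi^1$ is a sum of weights times $G(q_je)$.

In the first case, assume $\|F\|_{H^\beta}\le1$ and use \eqref{eq:f}. We have
\[
V_+V_-=e_+e_-+(\psi_+^1e_-+e_+\psi_-^1+\psi_+^1\psi_-^1)+\psi_+^2V_-+(e_++\psi_+^1)\psi_-^2 .
\]
The term $e_+e_-$ produces $\Delta^{-1}\vartheta_T(D)f$. Since
\[
f-\Delta F=\nabla\cdot((e^{2h}-1)\nabla F)+2e^{2h}\nabla b\cdot\nabla F,
\]
Bernstein's inequality shows that it differs from $\vartheta_T(D)F$ by $O(T^{-1/2})$. The three terms in the first bracket are covered by Lemma~\ref{lem:tri}(a). For the last two terms, \eqref{eq:first}, \eqref{eq:src} and Lemma~\ref{lem:avg}(i) give
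\[
T\,\E|X|\lessapprox T\cdot T^{1/2}\cdot T^{-3/2}\cdot T^{1-\sigma}=T^{1-\sigma}.
\]

In the second case, use Lemma~\ref{lem:high} and expand $\mathcal W(e_++\psi_+,e_-+\psi_-)$. The term $\mathcal W(e_+,e_-)$ is a series of terms $\theta\,\widehat W(k)$. The multiplier $\vartheta_T|k|^{-2}\overline\theta$ has a kernel of $L^1$ norm $O(T^{-2})$, so this term contributes $O(T^{-\sigma})$. By \eqref{eq:W1} and Lemma~\ref{lem:avg}(ii), $T\,\E|\mathcal W(\psi_+,\psi_-)|\lessapprox T^{1-\sigma}$.

The two mixed terms are symmetric. By \eqref{eq:W2} and transposition, $\mathcal W(\psi_+,e_-)$ is a series of terms
\[
\theta\int q_j\;\Z_iG_-(We_-)\;\Z_j(e_++\psi_+^1+\psi_+^2)\,dx .
\]
The parts containing $e_+$ and $\psi_+^1$ are covered by Lemma~\ref{lem:tri}(b). For the part containing $\psi_+^2$, we use \eqref{eq:first} with $\|q_j\|_*\lesssim1$ and get
\[
T\,\E|X|\lessapprox T\cdot T^{3/2-\sigma}\cdot T^{-3/2}\cdot T^{1-\sigma}=T^{2-2\sigma}.
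\]
All contributions are $\lessapprox T^{-2\delta}$.
\end{proof}

\section{Construction of the regularization strategy}\label{sec:4}

The first-order term in Lemma~\ref{lem:low} is not small at low frequencies. We make it small by changing the norm. For $\kappa,\lambda\ge1$ define
\[
\|H\|_\kappa^2=\inf\bigl\{\|e^{\kappa|x|^2/2}H_1\|_{L^2}^2+\lambda^2\|H_2\|_{H^{\beta-2}}^2:\ H=H_1+H_2\bigr\}.
\]
This is an equivalent Hilbert norm on $H^{\beta-2}(\R^3)$.

\begin{lemma}\label{lem:carl}
One can fix $\kappa$ and $\lambda$ so that, for all $a_1,a_2\in\K$ and $F\in C_c^\infty(B_2)$,
\[
\|\nabla(a_1+a_2)\cdot\nabla F\|_\kappa\le\tfrac18\|\Delta F\|_\kappa,\qquad\|F\|_{H^\beta}\lesssim\|\Delta F\|_\kappa .
\]
\end{lemma}

\begin{proof}
The second estimate follows from Poincar\'e's inequality and the equivalence of norms. For the first, put $E=e^{\kappa|x|^2/2}$. The symmetric and antisymmetric parts of $E\Delta E^{-1}$ are $\Delta+\kappa^2|x|^2$ and $-\kappa(2x\cdot\nabla+3)$. Their commutator is $4\kappa(-\Delta+\kappa^2|x|^2)$. This gives the classical Carleman estimate
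\[
2\kappa\|E\nabla U\|_{L^2}^2\le\|E\Delta U\|_{L^2}^2
\]
for compactly supported $U\in H^2$.

Let $\Delta F=H_1+H_2$ and $z=(\Delta-1)^{-1}H_2$, so that $\|z\|_{H^1}\le\|H_2\|_{H^{\beta-2}}$. The function $U=F-\varphi_2z$ satisfies $\Delta U=\varphi_2H_1-\varphi_2z-[\Delta,\varphi_2]z$. Hence
\[
\|E\nabla F\|_{L^2}\le(2\kappa)^{-1/2}\bigl(\|EH_1\|_{L^2}+C_\kappa\|H_2\|_{H^{\beta-2}}\bigr).
\]
With $\lambda\ge C_\kappa$ we get $\|E\nabla F\|_{L^2}\le\kappa^{-1/2}\|\Delta F\|_\kappa$. It remains to take $\kappa^{1/2}\ge16\sup_{a\in\K}\|\nabla a\|_{L^\infty}$.
\end{proof}

Let $M$ be a large truncation radius. Lemma~\ref{lem:high} needs a gap of a factor $K$ between the frequencies recovered and those discarded, so we use several radii at once. Fix an integer $J\ge2s/\delta$ and put $M_j=K^jM$. Define
\[
\mathbf Pa=(P_{M_j}\Delta a)_{j=0}^J,\qquad\mathbf\Phi(a)=(\Phi^{M_j}(a))_{j=0}^J,\qquad\|(H_j)\|_M^2=\sum_{j=0}^JM^{-j\delta}\|H_j\|_\kappa^2 .
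\]

Let $w$ be a difference of two elements of $\K$. For $L\ge M/K$ put $F_L=\varphi P_Lw$. Then $w=F_L+\varphi(1-P_L)w$, and
\begin{equation}\label{eq:tail}
\|(1-P_L)w\|_{L^\infty}+\|F_L-P_Lw\|_{H^2}\lesssim M^{-s}.
\end{equation}
The first bound is the usual approximation property of $C^s$. The second holds because the supports of $w$ and $1-\varphi$ are at distance at least $1/2$. If $L\ge KT$, then $\varphi(1-P_L)w$ is $O(M^{-s})$ times an oscillating function.

\begin{lemma}\label{lem:contr}
One can fix $T_0$ and then $M_0$ so that, for $M\ge M_0$ and $a_1,a_2\in\K$,
\[
\|\mathbf\Phi(a_1)-\mathbf\Phi(a_2)-\mathbf P(a_1-a_2)\|_M\le\tfrac12\|\mathbf P(a_1-a_2)\|_M+CM^{-s}.
\]
\end{lemma}

\begin{proof}
Put $w=a_1-a_2$ and $\mathbf b=\nabla(a_1+a_2)$. In this proof only $C'$ may depend on $T_0$.

Let $L\ge\max(M,KT)$. Apply Lemma~\ref{lem:diff}, then Lemma~\ref{lem:low} to $F_L$ and Lemma~\ref{lem:high} to $w-F_L$. For $T=T_0$, replace Lemma~\ref{lem:high} by the trivial bound $|X_a[F]|\le C'\|F\|_{L^\infty}$. Together with \eqref{eq:tail}, this gives
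\begin{gather*}
\Phi_T(a_1)-\Phi_T(a_2)=\vartheta_T(D)(\Delta w+\mathbf b\cdot\nabla F_L)+r_T,\\
\|r_T\|_\kappa\le T^{-\delta}\bigl(C\|F_L\|_{H^1}+C'M^{-s}\bigr).
\end{gather*}

Fix $j\le J$ and sum over $T\le M_j$. We take $L=M_j$ for $T\le M_j/K$, and $L=M_{j+1}$ for the remaining $T$. On frequencies $|k|\gtrsim M$, the $H^{\beta-2}$ norm is at most $CM^{-\delta}$ times the $L^2$ norm. Hence, if $M\ge KT_0$,
\begin{gather*}
\Phi^{M_j}(a_1)-\Phi^{M_j}(a_2)-P_{M_j}\Delta w=\mathbf b\cdot\nabla F_{M_j}+r,\\
\|r\|_\kappa\le CT_0^{-\delta}\|F_{M_j}\|_{H^1}+CM^{-\delta}\|F_{M_{j+1}}\|_{H^1}+C'M^{-s}.
\end{gather*}

Put $x_j=\|P_{M_j}\Delta w\|_\kappa$. By \eqref{eq:tail} and Lemma~\ref{lem:carl},
\[
\|\mathbf b\cdot\nabla F_{M_j}\|_\kappa\le\tfrac18x_j+CM^{-s},\qquad\|F_{M_j}\|_{H^\beta}\le C(x_j+M^{-s}).
\]
So if $T_0$ is large, the $j$th component of the expression in the lemma has norm at most $\frac14x_j+CM^{-\delta}x_{j+1}+C'M^{-s}$. Also $x_{J+1}\lesssim\|w\|_{H^\beta}\lesssim1$, since $\beta<s$.

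Summing with the weights $M^{-j\delta}$, we obtain the bound
\[
\tfrac14\|\mathbf Pw\|_M+CM^{-\delta/2}\bigl(\|\mathbf Pw\|_M+M^{-(J+1)\delta/2}\bigr)+C'M^{-s}.
\]
The claim follows for large $M$, because $J\delta\ge2s$.
\end{proof}

The linear map $\mathbf P$ is continuous on $\K$. It is injective there, since the Fourier transform of a compactly supported function is analytic. Thus $\mathbf P\K$ is a compact convex subset of a Hilbert space, homeomorphic to $\K$. The nearest point projection onto it is well defined and does not increase distances.

\begin{method}\label{method}
Regularized reconstruction from $\Lambda^\varepsilon\in Y$.
\begin{description}
\item[Step $1_\alpha$] Let $M$ be the largest power of two not exceeding $\max(1/\alpha,M_0)$. For $T_0\le T\le M_J$, write $B=B(\Lambda^\varepsilon)$ and compute
\[
B^\dagger=\bigl[\max(B^*B,e^{-M^2})\bigr]^{-1}B^*,\qquad
\mathbf t^\varepsilon=\langle(\Lambda^\varepsilon-\Lambda_1)B^\dagger e^{\zeta_+\cdot x},e^{\zeta_-\cdot x}\rangle .
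\]
Here $B^*$ is the Hilbert space adjoint, and the maximum is taken in the continuous functional calculus. Form $\Phi_T^\varepsilon$ and $\mathbf\Phi^\varepsilon$ with $\mathbf t^\varepsilon$ in place of $\mathbf t_a$.
\item[Step $2_\alpha$] Put $a^0=0$ and $N=\lceil s\log_2M\rceil$. For $0\le n<N$, let $a^{n+1}\in\K$ be such that $\mathbf Pa^{n+1}$ is the point of $\mathbf P\K$ nearest to
\[
\mathbf Pa^n+\mathbf\Phi^\varepsilon-\mathbf\Phi(a^n).
\]
\item[Step $3_\alpha$] Put $\mathcal R_\alpha\Lambda^\varepsilon=e^{2\tilde a}|_\Omega$, where
\[
\tilde a=a^N+\operatorname{Re}\sum_{T_0<T\le M/K}\Delta^{-1}\bigl(\Phi_T^\varepsilon-\Phi_T(a^N)\bigr).
\]
\end{description}
\end{method}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By polynomial approximation, $B\mapsto B^\dagger$ is uniformly continuous on bounded sets. So Step $1_\alpha$ is continuous on $Y$. The maps $a\mapsto\Phi_T(a)$ are continuous on $\K$ by Lemma~\ref{lem:diff}. Hence $\mathcal R_\alpha$ is continuous on $Y$.

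Let $\gamma=e^{2a}\in D_s$ and $\|\Lambda^\varepsilon-\Lambda_\gamma\|_Y\le\varepsilon$. We show that, for a suitable $C_0$,
\begin{equation}\label{eq:goal}
\|\mathcal R_\alpha\Lambda^\varepsilon-\gamma\|_{L^\infty}\lesssim\alpha^s\qquad\text{if $\alpha$ is small and }\varepsilon\le e^{-C_0/\alpha}.
\end{equation}
This includes exact data, and it implies every assertion of the theorem.

All complex frequencies used satisfy $t\le2K^JM$, and $M\le1/\alpha$. So for large $C_0$ and small $\alpha$, Lemma~\ref{lem:bie} applies. It gives $B^*B\ge e^{-M^2}$, hence $B^\dagger=B^{-1}$, and $|\mathbf t^\varepsilon-\mathbf t_a|\le e^{-M}$. Replacing $\Phi_T^\varepsilon$ by $\Phi_T(a)$ therefore costs $O(M^{-s})$ in each norm used below.

Since $\mathbf Pa\in\mathbf P\K$, the projection property and Lemma~\ref{lem:contr} give
\begin{align*}
\|\mathbf P(a-a^{n+1})\|_M&\le\|\mathbf\Phi^\varepsilon-\mathbf\Phi(a^n)-\mathbf P(a-a^n)\|_M\\
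&\le\tfrac12\|\mathbf P(a-a^n)\|_M+CM^{-s}.
\end{align*}
As $\|\mathbf Pa\|_M\lesssim1$, the difference $w=a-a^N$ satisfies $\|\mathbf Pw\|_M\lesssim M^{-s}$. By Lemma~\ref{lem:carl} and \eqref{eq:tail},
\[
\|F_M\|_{H^\beta}\lesssim M^{-s}.
\]

For $T_0<T\le M/K$, apply Lemma~\ref{lem:diff} and then Lemma~\ref{lem:sup} to $F_M$ and $w-F_M$. This gives
\[
\|\Delta^{-1}(\Phi_T(a)-\Phi_T(a^N))-\vartheta_T(D)F_M\|_{L^\infty}\lesssim T^{-\delta}M^{-s}.
\]
Summing over $T$, we find that, uniformly on $\R^3$,
\[
a-\tilde a=(1-P_{M/K})w+P_{M/K}(w-F_M)+P_{T_0}F_M+O(M^{-s}).
\]
The first two terms are $O(M^{-s})$ by \eqref{eq:tail}. The third is at most $C\|F_M\|_{L^2}\lesssim M^{-s}$. This proves \eqref{eq:goal}.
\end{proof}

\section{Optimality of the rate}\label{sec:5}

Suppose that two conductivities agree outside a Lipschitz subdomain $\Omega'$ of $\Omega''$. Alessandrini's identity
\[
\langle(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})u_1,u_2\rangle=\int(\gamma_1-\gamma_2)\nabla u_1\cdot\nabla u_2\,dx
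\]
has the same right-hand side on both domains. Hence
\begin{equation}\label{eq:transfer}
\|\Lambda_{\gamma_1}^{\Omega''}-\Lambda_{\gamma_2}^{\Omega''}\|\lesssim\|\Lambda_{\gamma_1}^{\Omega'}-\Lambda_{\gamma_2}^{\Omega'}\| .
\end{equation}
The next proof uses the parametrization of sign patterns from Pinkus's proof of the Hobby--Rice theorem \cite{Pin}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
After a translation, assume that $B_{2r}\subset\Omega_\rho$. For $y$ in the unit sphere $S^N\subset\R^{N+1}$, divide $[r/2,r]$ into consecutive intervals of lengths $ry_j^2/2$. Let $H_y$ equal $\operatorname{sgn}y_j$ on the $j$th interval and zero outside $[r/2,r]$. The map $y\mapsto H_y$ is odd, and continuous into $L^1$.

Let $\tilde H_y$ be the mollification of $H_y$ by a nonnegative kernel of radius $r/(8N+16)$. Since $H_y$ has at most $N+2$ jumps, $|\tilde H_y|=1$ on a subset of $[r/2,r]$ of measure at least $r/4$. Put
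\[
\gamma_y(x)=1+cN^{-s}\tilde H_y(|x|).
\]
For a small $c>0$ independent of $N$, we have $\gamma_y\in D_s$ and $\gamma_y=1$ outside $B_{3r/2}$. Also $\|\gamma_y-\gamma_{-y}\|_{L^1}\gtrsim N^{-s}$.

On $B_{2r}$, the Dirichlet-to-Neumann map of $\gamma_y$ acts on spherical harmonics of degree $n$ as a real scalar $\lambda_n(y)$. It is continuous in $y$, and $\lambda_0=0$. By the Borsuk--Ulam theorem there is $y$ with
\[
\lambda_n(y)=\lambda_n(-y)\qquad\text{for }1\le n\le N .
\]

Let $U$ be the harmonic extension of a real $L^2$-normalized spherical harmonic of degree $n$, and let $u$ be its $\gamma_{\pm y}$-harmonic extension. The energy estimate gives $\|\nabla(u-U)\|_{L^2}\lesssim\|\nabla U\|_{L^2(B_{3r/2})}$. By Alessandrini's identity, $\lambda_n(\pm y)$ therefore differs from the eigenvalue for $\gamma=1$ by at most
\[
C\|\nabla U\|_{L^2(B_{3r/2})}^2\lesssim n(3/4)^{2n}.
\]
With \eqref{eq:transfer} we get $\|\Lambda_{\gamma_y}-\Lambda_{\gamma_{-y}}\|_Y\le C(3/4)^{2N}$. Take the smallest $N$ for which this is at most $\varepsilon$.

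The datum $\Lambda_{\gamma_y}$ is then compatible with both conductivities at noise level $\varepsilon$. Any reconstruction from it has $L^1$ error $\gtrsim N^{-s}$ for one of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By scaling, assume that $\overline\Omega\subset B_{1/2}$. Failure for $\tau>s$ follows from Theorem~\ref{thm:lower}.

Let $\varepsilon=\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_Y$ and $w=\gamma_1-\gamma_2$. We use H\"older stability at the boundary \cite{Ale90} (see also \cite{AG}): under the present hypotheses there is $\theta\in(0,1]$ such that $|\partial^nw|\le C\varepsilon^\theta$ on $\partial\Omega$ for all integers $0\le n<s$.

Put $r=\varepsilon^{\theta/s}$. By Taylor's formula, $|\partial^nw|\lesssim r^{s-n}$ within distance $3r$ of $\partial\Omega$. Let $\chi\in C_c^\infty(\Omega)$ satisfy $0\le\chi\le1$ and $|\partial^n\chi|\lesssim r^{-n}$, with $\chi=1$ at distance at least $2r$ from $\partial\Omega$. Then $\chi w$ is bounded in $C^s(\R^3)$, and $|w-\chi w|\lesssim\varepsilon^\theta$ in $\Omega$.

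Extend $\gamma_2$ to a positive $C^s$ function $\tilde\gamma_2$ equal to one outside $B_{3/4}$, with uniform bounds. Put $\tilde\gamma_1=\tilde\gamma_2+\chi w$. The map $\gamma\mapsto\Lambda_\gamma$ is Lipschitz in the uniform norm. So the Dirichlet-to-Neumann maps of $\tilde\gamma_1$ and $\tilde\gamma_2$ differ by $O(\varepsilon^\theta)$ on $\partial\Omega$, and by \eqref{eq:transfer} also on $\partial B_1$.

Apply Theorem~\ref{thm:main} on $B_1$, regarding $\Lambda_{\tilde\gamma_1}$ as a noisy datum for both conductivities. This gives $\|\chi w\|_{L^\infty}\lesssim|\log\varepsilon|^{-s}$, and hence the same bound for $w$.
\end{proof}

\section{Conclusions}

For every $s>1$, the optimal worst-case error in the three-dimensional Calder\'on problem on $C^s$ is of order $|\log\varepsilon|^{-s}$, in all $L^p$ norms. For conductivities equal to one near the boundary, Method~\ref{method} attains it with a truncation radius proportional to $|\log\varepsilon|$. Every estimate of Section~\ref{sec:3} gains only a power of $T^{1-\sigma}$, so the proof does not decide whether the rate $|\log\varepsilon|^{-1}$ holds for Lipschitz conductivities. The method has not been tested numerically.

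\end{document}
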